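\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\rH}{\mathrm H}
\newcommand{\rR}{\mathrm R}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title[The Hodge bundle and surfaces of general type]{Ampleness of the Hodge line bundle on the moduli of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{} A canonical surface is an integral complex projective surface with at worst rational double points whose dualizing sheaf is ample. These are exactly the canonical models of the surfaces of general type. Those with given $K^2$ and $\chi(\OO)$ have a quasi-projective coarse moduli space $M$ (\cite{Gi}). The line bundles $\det f_*(\omega_{X/T}^{k})$ attached to families $f:X\to T$ of such surfaces define $\Q$-line bundles on $M$, and Viehweg \cite{V} proved that they are ample for $k\geq 2$. Here we settle the remaining case $k=1$.

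\begin{thm}\label{main}
The Hodge line bundle $\lambda=\det f_*\omega_{X/T}$ is ample on $M$. So is $\lambda_1=\det \rR f_*\omega_{X/T}$.
\end{thm}

Hodge theory gives the ampleness of $\lambda$ for families whose period map is quasi-finite (\cite{BBT}). For surfaces of general type, however, the period map can have fibers of positive dimension (\cite{To}), and it is constant when $p_g=0$. In these cases the theorem is a restriction on the moduli space itself.

\begin{cor}\label{cor}
(i) The moduli space of surfaces of general type with $p_g=0$ is quasi-affine.

(ii) Let $h:Z\to B$ be a smooth projective family of minimal surfaces of general type over a smooth connected quasi-projective variety. Assume that the monodromy group of $\rR^2h_*\Q$ is finite, as it is when the period map is constant. If $B$ is projective, then all fibers of $h$ are isomorphic. If the moduli map $B\to M$ is quasi-finite, then $B$ is quasi-affine.
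\end{cor}

Part (i) uses no classification of the surfaces with $p_g=0$ (see \cite{BCP} for a survey). To our knowledge, it was not known in general whether their moduli space can contain a complete curve. The closest earlier results are in Kodaira dimension zero. Borcherds \cite{Bo} proved the analogue of (i) for Enriques surfaces, and an isotriviality theorem for all minimal surfaces of Kodaira dimension zero is in \cite{BKPS}. Pappas \cite{P} deduced Borcherds' theorem from the Grothendieck-Riemann-Roch identity $24\,c_1(\rR f_*\OO_X)=f_*(c_1c_2)$, which we also need.

For Enriques surfaces the required positivity comes from the Torelli theorem. Here it comes from the semistability of the cotangent sheaf. We show that the class $f_*(K\cdot(4c_2-K^2))$ is weakly positive (Proposition \ref{bog}). Riemann-Roch then expresses $\lambda_1$ as a positive combination of this class and an ample one. Proposition \ref{bog} is a variant of Moriwaki's relative Bogomolov inequality \cite{Mo}, which concerns vector bundles on families of curves over a smooth base. We have to allow an arbitrarily singular base and a sheaf that is not locally free, so we give a full proof. The use of high symmetric powers in it goes back to \cite{Bg} and \cite{Mo}, and that of determinantal sections to \cite{Fa}.

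In the last section we observe that the ampleness of $\lambda$ fails in every dimension $\geq 3$, and prove a partial extension of Corollary \ref{cor} (ii) to all dimensions.

\section{} All schemes are of finite type over $\C$, and points are closed points. Our reference for stable surfaces is \cite{K2}.

Let $f:X\to T$ be a flat projective family of canonical surfaces. It is a local complete intersection morphism, and we write $\omega=\omega_{X/T}$ and $\Omega=\Omega^1_{X/T}$. The fibers have rational singularities, so the sheaves $\rR^if_*\OO_X$ are locally free and commute with base change (\cite{DJ}, \cite[\S 2.5]{K2}). By duality, $\rR^if_*\omega=(\rR^{2-i}f_*\OO_X)^\vee$. We write $\Pic(T)_\Q=\Pic(T)\otimes\Q$ additively and put $\lambda_k=\det\rR f_*\omega^k$. Then
\begin{equation}\label{lam}
\lambda=\lambda_1+\det(\rR^1f_*\OO_X)^\vee .
\end{equation}

Let $\MM$ be the moduli stack whose coarse space is $M$. We begin by replacing it with a scheme.

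\begin{prop}\label{cover}
There are a projective scheme $\overline T$, an open subscheme $T\subset \overline T$, a finite flat surjective morphism $p:T\to\MM$ and an integer $m_0\geq 2$ such that the corresponding family $f:X\to T$ has the following properties.

(i) The line bundle $\omega^{m_0}$ is relatively very ample, and $\lambda_{m_0}$ is ample on $T$.

(ii) For every positive multiple $m$ of $m_0$, the sheaf $E_m=f_*\omega^m$ commutes with base change and is the restriction of a nef vector bundle on $\overline T$.
\end{prop}

\begin{proof}
The stack $\MM$ is open in the stack $\overline\MM$ of stable surfaces with the same $K^2$. This is a proper Deligne-Mumford stack with projective coarse space. For all sufficiently large and divisible $m$, the $m$-th reflexive power of the dualizing sheaf of its universal family is a relatively very ample line bundle without higher cohomology on the fibers. Its direct image is a nef vector bundle, whose determinant is ample on the coarse space. For these facts see \cite{K1}, \cite{Fj}, \cite{KP}, \cite{PX} and \cite{K2}.

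The frame bundle of this direct image is an algebraic space, so $\overline\MM$ is a quotient stack. By \cite[Theorem 2.1]{KV}, a separated Deligne-Mumford quotient stack with quasi-projective coarse space has a finite flat cover by a scheme. Let $\overline T\to\overline\MM$ be such a cover, and let $T$ be the inverse image of $\MM$.
\end{proof}

Since $T$ is not complete, we have to measure positivity by sections rather than by degrees on curves. Let $U$ be a quasi-projective scheme and $x\in U$. Denote by $P_x\subset\Pic(U)_\Q$ the set of positive rational multiples of classes of line bundles that have a global section not vanishing at $x$. This is a convex cone which contains the ample classes. Following Viehweg, we call $\alpha\in\Pic(U)_\Q$ {\sl weakly positive at $x$} if $\alpha+A\in P_x$ for every ample $A\in\Pic(U)_\Q$. Recall that the ample classes form an open subset of each finite-dimensional subspace of $\Pic(U)_\Q$.

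\begin{lemma}\label{wp}
(i) Suppose that $\alpha_n\to\alpha$ in a finite-dimensional subspace of $\Pic(U)_\Q$. If the $\alpha_n$ are weakly positive at $x$, then so is $\alpha$.

(ii) If $\alpha$ is weakly positive at every point of $U$ and $A$ is ample, then $\alpha+A$ is ample.

(iii) Let $U$ be open in a projective scheme $\overline U$, and let $E$ be a nef vector bundle of rank $\geq 2$ on $\overline U$. Let $\pi:V\to U$ be the complement of the zero section in the total space of $E|_U$. If $L$ is a line bundle on $U$ and $\pi^*L$ has a section that does not vanish at some point over $x$, then $L$ is weakly positive at $x$.
\end{lemma}

\begin{proof}
(i) Write $\alpha+A=(\alpha_n+A/2)+(A/2+\alpha-\alpha_n)$. The last term is ample for large $n$.

(ii) Fix $x$. As $\alpha+A/2\in P_x$, a multiple of $\alpha+A$ is the class of $L\otimes A'$, where $A'$ is an ample line bundle and $L$ has a section $s$ with $s(x)\neq0$. Some power $A'^k$ has a section $t$ whose non-vanishing locus is an affine neighborhood of $x$ contained in $\{s\neq 0\}$. The section $s^kt$ has the same non-vanishing locus. Such affine open sets cover $U$, so $\alpha+A$ is ample.

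(iii) Since the rank is at least $2$, we have $\pi_*\OO_V=\bigoplus_{j\geq0}\Sym^j(E^\vee)|_U$. Hence one of the homogeneous components of the given section is a homomorphism $\Sym^jE|_U\to L$ which is surjective at $x$. Let $A$ be an ample line bundle on $\overline U$ and let $k\geq1$. The bundle $\Sym^k(\Sym^jE)\otimes A$ is ample (\cite[\S 6.2]{L}), so its $l$-th symmetric power is globally generated for large $l$. Over $U$, this symmetric power maps to $(L^k\otimes A)^l$, surjectively at $x$. Thus $L+A/k\in P_x$ for all $k$, and (i) applies.
\end{proof}

\section{} Until Proposition \ref{bog} has been proved, we replace the scheme $T$ of Proposition \ref{cover} by a connected component of $T_{\rm red}$.

Because $T$ may be singular, we take Chern classes in the ring $\Gr^*$ associated with the $\gamma$-filtration on the rational Grothendieck ring of vector bundles. The determinant identifies $\Gr^1(T)$ with $\Pic(T)_\Q$. The Grothendieck-Riemann-Roch theorem for projective local complete intersection morphisms (\cite[Exp.~VIII]{SGA}, \cite[Ch.~V]{FL}) provides a map $f_*:\Gr^3(X)\to\Pic(T)_\Q$ such that
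\begin{equation}\label{GRR}
\det\rR f_*G=f_*\big([\ch(G)\cdot\Td(T_f)]_3\big)
\end{equation}
for every virtual vector bundle $G$ on $X$. Here $T_f$ is the virtual relative tangent bundle. Put
$$
K=c_1(\omega)=-c_1(T_f),\qquad c_2=c_2(T_f),\qquad \Delta=4c_2-K^2 .
$$

\begin{lemma}\label{sym}
(i) Locally on $X$, the sheaf $\Sym^k\Omega$ has a resolution
$$
0\to\OO_X^a\to\OO_X^b\to\Sym^k\Omega\to0
$$
in which the first map is split injective wherever $f$ is smooth.

(ii) It has a finite global resolution by vector bundles, and modulo terms of degree $\geq3$,
$$
\ch(\Sym^{2n}\Omega\otimes\omega^{-n})\equiv(2n+1)-\frac{n(n+1)(2n+1)}{6}\,\Delta .
$$
\end{lemma}

\begin{proof}
Embed $X$ in a projective space over $T$. The conormal sequence presents $\Omega$ as the cokernel of a map of vector bundles $F_1\to F_0$, and $T_f=F_0^\vee-F_1^\vee$. A rational double point has embedding dimension $3$. So $F_1\to F_0$ is locally the direct sum of an isomorphism and a map $(a_1,a_2,a_3):\OO_X\to\OO_X^3$, where the $a_i$ have no common zero on the smooth locus of $f$.

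Consequently $\Sym^k\Omega$ is locally the cokernel of the map $\Sym^{k-1}\OO_X^3\to\Sym^k\OO_X^3$ given by multiplication by $\ell=\sum a_i\xi_i$, where the $\xi_i$ are the basis of $\OO_X^3$. This map is split injective on the smooth locus of $f$. It is therefore injective on each fiber of $f$, and hence injective. This proves (i).

It also shows that $F_1$ locally generates the kernel of $\Sym^\bullet F_0\to\Sym^\bullet\Omega$ by a regular sequence. So the Koszul complex with terms $\wedge^iF_1\otimes\Sym^{k-i}F_0$ resolves $\Sym^k\Omega$, and the class of $\Sym^k\Omega$ is the $k$-th symmetric power of $F_0-F_1$ in the sense of $\lambda$-rings. In degrees $\leq 2$ its Chern character is a universal polynomial in the rank and the first two Chern classes of $F_0-F_1$. We may thus compute as for a rank two bundle with Chern roots $y_1,y_2$. Then $\Sym^{2n}\Omega\otimes\omega^{-n}$ has roots $j(y_1-y_2)$ for $-n\leq j\leq n$, and $(y_1-y_2)^2=-\Delta$. The formula follows.
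\end{proof}

Define two classes in $\Pic(T)_\Q$ by
$$
\kappa=f_*(K^3),\qquad \delta=f_*(K\cdot\Delta).
$$
Since $\Td(T_f)=1-K/2+(K^2+c_2)/12-Kc_2/24+\cdots$, formula (\ref{GRR}) for $G=\omega^k$ gives
$$
24\,\lambda_1=f_*(K\cdot c_2),\qquad
\lambda_k=(2k-1)\Big(\frac{k(k-1)}{12}\,\kappa+\lambda_1\Big).
$$
In particular $\delta=96\lambda_1-\kappa$. Eliminating $\kappa$, we get
\begin{equation}\label{key}
(8k^2-8k+1)\,\lambda_1=\frac{1}{2k-1}\,\lambda_k+\frac{k(k-1)}{12}\,\delta .
\end{equation}

\begin{prop}\label{bog}
The class $\delta$ is weakly positive at every point of $T$.
\end{prop}

\begin{proof}
Fix $x\in T$ and let $S=f^{-1}(x)$. The tangent sheaf of a canonical surface is slope semistable with respect to $K_S$ (\cite{En}, \cite{Gu}). By Flenner's theorem \cite{Fl}, a semistable sheaf on a normal polarized surface stays semistable on a general curve of sufficiently large degree. Hence there are a multiple $m$ of $m_0$ and a section $v\in\rH^0(S,\omega_S^m)$ whose zero scheme $C$ is a smooth connected curve in the smooth locus of $S$, such that the rank two bundle $\Omega|_C$ is semistable. Put
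$$
G_n=\Sym^{2n}\Omega\otimes\omega^{m+2-n}.
$$
In characteristic zero, symmetric powers of semistable bundles are semistable. So $G_n|_C$ is semistable, of rank $2n+1$ and of slope $(m+2)K_S\cdot C$. This exceeds $2g(C)-2=(m+1)K_S\cdot C$. Therefore
\begin{equation}\label{coh}
\rH^1(C,G_n|_C)=0,\qquad h^0(C,G_n|_C)=(2n+1)w,
\end{equation}
with $w>0$ independent of $n$.

\smallskip
{\sl Step 1: a map from $G_n$ to a line bundle.} Choose a very ample line bundle $H$ on the quasi-projective scheme $X$ such that $\mathcal Hom(\Omega,H)$, $\omega\otimes H$ and $\omega^{-m-2}\otimes H$ are globally generated. Note that $\rH^0(X,H^j)\to\rH^0(C,H^j)$ is surjective for large $j$, since $H$ embeds $C$ as a closed subscheme of a projective space. Put $c=2w+1$ and $r=(c+3)n+1$. We claim that for large $n$ there is a homomorphism
$$
\psi:G_n\to H^r,
$$
defined on all of $X$, which is injective on $W=\rH^0(C,G_n|_C)$.

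The sheaf $\Omega$ is locally free along $C$. Taking products of sections of the three sheaves above, we obtain homomorphisms $u_1,\dots,u_N:G_n\to H^{3n+1}$ which generate $\mathcal Hom(G_n,H^{3n+1})$ along $C$. For each non-zero $\sigma\in W$, some $u_j(\sigma)$ is then non-zero. Since $C$ is integral, the linear map
$$
\rH^0(C,H^{cn})^N\to\rH^0(C,H^r),\qquad (t_j)\mapsto\sum_j t_ju_j(\sigma),
$$
has rank at least $h^0(C,H^{cn})\geq cn+1-g(C)$. For large $n$ this is at least $\dim W$, by (\ref{coh}). The lines $\C\sigma$ form a family of dimension $\dim W-1$, so the kernels of these maps do not cover $\rH^0(C,H^{cn})^N$. Take $(t_j)$ outside their union, lift the $t_j$ to $X$, and put $\psi=\sum t_ju_j$. This proves the claim.

For large $n$ we can also choose $\tau_1,\dots,\tau_e\in\rH^0(X,H^r)$ whose restrictions to $C$ form a basis of a complement to $\psi(W)$ in $\rH^0(C,H^r)$.

\smallskip
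{\sl Step 2: a determinant.} Let $\pi:V\to T$ be the complement of the zero section in the total space of $E_m$. It is connected, and $v$ is a point of $V$ over $x$. On $X_V=X\times_TV$ there is a tautological section of $\omega^m$, which is non-zero on every fiber. The fibers are integral, so its zero scheme $Y$ is a Cartier divisor and $\rho:Y\to V$ is flat. The fibers of $\rho$ are curves without embedded points, and $\rho^{-1}(v)=C$.

A canonical surface has only finitely many singular points. So the map $\OO^a\to\OO^b$ of Lemma \ref{sym} (i) is generically injective, and hence injective, on every fiber of $\rho$. It follows that this map is injective on $Y$ and that $G_n|_Y$ is flat over $V$. In particular
$$
0\to G_n\otimes\omega^{-m}\to G_n\to G_n|_Y\to0
$$
is exact on $X_V$. The same holds with $H^r$ in place of $G_n$. By flat base change,
$$
\det\rR\rho_*(H^r|_Y)\otimes\det\rR\rho_*(G_n|_Y)^{-1}\simeq\pi^*\Theta_n,
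$$
where $\Theta_n$ is the line bundle on $T$ given by
\begin{equation}\label{theta}
\Theta_n=\det\rR f_*\Big(\big([\OO_X]-[\omega^{-m}]\big)\cdot\big([H^r]-[G_n]\big)\Big).
\end{equation}

For large $n$, the bundle $H^r$ has no higher cohomology on any fiber of $\rho$, so $Q=\rR\rho_*(H^r|_Y)$ is a vector bundle in degree $0$. By flatness, $\rR\rho_*(G_n|_Y)$ is locally represented by a complex of vector bundles in degrees $0$ and $1$. Both commute with base change. Consider the morphism
$$
(\psi,\tau_1,\dots,\tau_e):\ \rR\rho_*(G_n|_Y)\oplus\OO_V^e\longrightarrow Q .
$$
Its cone is locally represented by a complex of vector bundles $D^{-1}\to D^0$. By (\ref{coh}) and Step 1, the cone is acyclic at $v$. Since $V$ is connected, $D^{-1}$ and $D^0$ have equal rank everywhere. The determinants of the maps $D^{-1}\to D^0$ glue to a global section of the determinant of the cone (\cite{KM}), which is $\pi^*\Theta_n$. This section does not vanish at $v$. By Proposition \ref{cover} (ii) and Lemma \ref{wp} (iii), $\Theta_n$ is weakly positive at $x$ for all large $n$.

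\smallskip
{\sl Step 3: the limit.} We compute (\ref{theta}) by (\ref{GRR}):
$$
\Theta_n=f_*\Big(\big[(1-e^{-mK})\cdot(e^{r\,c_1(H)}-\ch(G_n))\cdot\Td(T_f)\big]_3\Big).
$$
The first factor has no constant term, so only the terms of degree $\leq2$ of the second factor contribute. As $r$ is linear in $n$, those of $e^{r\,c_1(H)}$ are polynomials of degree $\leq2$ in $n$. By Lemma \ref{sym} (ii), those of $\ch(G_n)$ form a cubic polynomial in $n$ with leading term $-n^3\Delta/3$. Hence
$$
\Theta_n=\frac{m}{3}\,n^3\,\delta+n^2\beta_2+n\beta_1+\beta_0
$$
with $\beta_i\in\Pic(T)_\Q$ independent of $n$. Now apply Lemma \ref{wp} (i) to the sequence $3\Theta_n/(mn^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be as in Proposition \ref{cover}. Take $k=m_0$ in (\ref{key}). The class $\lambda_{m_0}$ is ample, so Proposition \ref{bog} and Lemma \ref{wp} (ii) show that $\lambda_1$ is ample on $T_{\rm red}$.

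The fibers of $f$ are normal and their irregularity is locally constant. Over $T_{\rm red}$, the relative $\Pic^0$ is therefore a projective abelian scheme (\cite[\S 5]{Kl}), with Lie algebra $\rR^1f_*\OO_X$. Thus $\det(\rR^1f_*\OO_X)^\vee$ is pulled back from the Hodge line bundle of a moduli stack of polarized abelian varieties. By \cite{BB}, some power of it is globally generated. So (\ref{lam}) shows that $\lambda$ is ample on $T_{\rm red}$ too. Ampleness is insensitive to nilpotents, so both classes are ample on $T$.

It remains to descend to $M$, which we may assume connected. Let $L$ be a line bundle on $M$ which pulls back to a positive power of $\lambda$, or of $\lambda_1$, on $\MM$. Let $A$ be an ample line bundle on $M$, and choose $k$ such that $L'=L^k\otimes A^{-1}$ is ample on $T$. Given $y\in M$, some power of $L'$ has a section on $T$ which vanishes at none of the finitely many points over $y$. Its norm under the finite flat map $p$ is a section of a power of $L'$ on $\MM$, hence on $M$, which does not vanish at $y$. So $L'$ is weakly positive at every point of $M$, and $L^k=L'\otimes A$ is ample by Lemma \ref{wp} (ii).
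\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Surfaces of general type with $p_g=0$ have $\chi(\OO)=1$ and $1\leq K^2\leq 9$, so they fill finitely many connected components of the spaces $M$. On these $f_*\omega=0$, so $\lambda$ is trivial. By the theorem the structure sheaf is ample, which means that the space is quasi-affine.

(ii) The relative canonical model of $h$ is a family of canonical surfaces with the same Hodge bundle $h_*\omega_{Z/B}$. Let $\mu:B\to M$ be its moduli map. Take a finite \'etale cover $B'\to B$ on which $\rR^2h_*\Q$ is constant, and a smooth projective compactification $\overline Z$ of $Z\times_BB'$. By Deligne's invariant cycle theorem \cite[4.1.1]{D}, restriction from $\rH^2(\overline Z,\Q)$ to $\rH^2$ of a fiber is a surjective morphism of Hodge structures. Its kernel does not depend on the fiber. So suitable regular $2$-forms on $\overline Z$ trivialize the Hodge bundle over $B'$. Taking norms, we see that $\mu^*\lambda=0$ in $\Pic(B)_\Q$.

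If $B$ is projective, the ampleness of $\lambda$ forces $\mu$ to contract every curve, so $\mu$ is constant. The canonical models of the fibers are then isomorphic, and so are their minimal resolutions. If $\mu$ is quasi-finite, it is a quasi-affine morphism by Zariski's main theorem. Then $\mu^*\lambda$ is ample, and $B$ is quasi-affine.
\end{proof}

\section{} Theorem \ref{main} is special to surfaces. Multiply the fibers of a Kodaira fibration by a fixed surface with ample canonical bundle and $p_g=0$, and by any number of fixed curves of genus two. In each dimension $\geq3$, this gives a non-isotrivial complete family of canonically polarized manifolds for which $\lambda$ is trivial. The isotriviality statement of Corollary \ref{cor} does extend to all dimensions under a topological hypothesis, with the Hodge-Riemann relations taking the place of semistability.

\begin{prop}\label{high}
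Let $f:X\to B$ be a smooth projective family of canonically polarized manifolds of dimension $n$ over a smooth connected projective curve. Assume that a fiber $F$ has no rational cohomology in odd degrees, and that the monodromy on $\rH^*(F,\Q)$ is finite. Then all fibers of $f$ are isomorphic.
\end{prop}

\begin{proof}
After a finite \'etale base change the monodromy is trivial. Then $\rH^*(X)\to\rH^*(F)$ is surjective and the bundles $\rR^qf_*\Omega^p_{X/B}$ are trivial (\cite{D}). Put $c_i=c_i(T_f)$ and $K=-c_1$. As in \cite{BCOV}, the component of degree $n+1$ of $\sum_p(-1)^pp\,\ch(\Omega^p_{X/B})\cdot\Td(T_f)$ is $-c_1c_n/12$. Grothendieck-Riemann-Roch therefore gives
\begin{equation}\label{zero}
K\cdot c_n=0 .
\end{equation}

Suppose that the moduli map is not constant. Then $K$ is nef and $K^{n+1}>0$ (\cite{V}, \cite{PX}). Let $\phi$ be the class of a fiber, so that $L=K+t\phi$ is ample for rational $t>0$. By the Leray-Hirsch theorem, $\rH^{\rm ev}(X,\RR)$ is a free module over $\RR[\phi]/(\phi^2)$. Let $(e_i)$ and $(e_i^\vee)$ be dual bases for the pairing $f_*(ab)$. The diagonal of $X\times_BX$ has class $\sum e_i\otimes e_i^\vee$, so $c_n=\sum e_ie_i^\vee$. Hence the trace of multiplication by $L$ on this module is $(L\cdot c_n)\phi$.

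For even $k\leq n$, let $P^k\subset\rH^k(X,\RR)$ be the Hodge substructure of classes that are killed by $L^{n+2-k}$ and have primitive restriction to $F$. In even degree $j$, the kernel of restriction is $\phi\rH^{j-2}(F)$. By the hard Lefschetz theorem on $F$, multiplication by $L^{n+2-k}$ maps $\phi\rH^{k-2}(F)$ isomorphically onto $\phi\rH^{2n+2-k}(F)$. It follows that $P^k$ restricts isomorphically onto $\rH^k_{\rm prim}(F)$.

For $a\in P^k$, the class $L^{n+1-k}a$ restricts to zero on $F$ and is killed by $L$. So
$$
L^{n+1-k}a=\phi\,L^{n-k}u_k(a)
$$
for a unique endomorphism $u_k$ of $P^k$. As $a$ runs through bases of the $P^k$ and $0\leq i\leq n-k$, the classes $L^ia$ form a basis of $\rH^{\rm ev}(X,\RR)$ over $\RR[\phi]/(\phi^2)$. Computing the trace in this basis gives $L\cdot c_n=\sum_k{\rm tr}(u_k)$. Moreover, for $a,b\in P^k$,
$$
\int_Xa\,b\,L^{n+1-k}=\int_Fu_k(a)\,b\,L^{n-k}.
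$$
By the Hodge-Riemann relations on $X$ and on $F$, the map $u_k$ compares two positive definite hermitian forms on $P^k\otimes\C$. Its eigenvalues are therefore positive, and
$$
L\cdot c_n\geq{\rm tr}(u_0)=L^{n+1}/K_F^n .
$$
Letting $t\to0$, we find $K\cdot c_n\geq K^{n+1}/K_F^n>0$. This contradicts (\ref{zero}).
\end{proof}

\begin{Remark}
Let $N$ be a closed irreducible subvariety of positive dimension in the moduli space of surfaces of general type with $p_g=0$, and let $\overline N$ be its closure in the moduli space of stable surfaces. Then $\overline N-N$ contains a divisor of $\overline N$. Otherwise a general complete intersection curve in $\overline N$ would lie in $N$, against Corollary \ref{cor} (i). In particular, every such surface that moves in moduli has a stable degeneration with singularities worse than rational double points.
\end{Remark}

\end{document}
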